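\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\G}{\Gamma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Grothendieck's dessins in high genus]{Asymptotic enumeration of Grothendieck's dessins\\ in high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The evolution equation for Grothendieck's {\em dessins d'enfants} determines their numbers recursively. Here the numbers are evaluated asymptotically, including the polynomial factor and the constant. An explicit formula is obtained for the number of dessins of degree $d$ and genus $g$, valid as $g\to\infty$ uniformly in the whole range $d\geq 2g+1$. A second formula counts dessins with given numbers of preimages of $0,1$ and $\infty$. It holds for arbitrary numbers of preimages when $g$ is of order $d$, and for arbitrary $g\to\infty$ when the three numbers are of order $d$.
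\end{abstract}

\maketitle

\section{Introduction and preliminaries}

A {\em Belyi pair} is a compact connected Riemann surface together with a meromorphic function ramified only over $0,1,\infty$. Isomorphism classes of such pairs correspond to connected bicolored ribbon graphs, or {\em dessins d'enfants}, see \cite{LZ}. If the function has degree $d$ and the points $0,1,\infty$ have $k_1,k_2,k_3$ preimages, then the genus $g$ is given by
\[
n:=k_1+k_2+k_3=d+2-2g .
\]
A dessin is {\em marked} if one of its $d$ edges is distinguished. Let $\N_d(\bk)$ be the number of marked dessins with given $d$ and $\bk=(k_1,k_2,k_3)$. Let $\widetilde G_{d,g}$ be the number of marked dessins (equivalently, rooted hypermaps) of degree $d$ and genus $g$. Put
\[
f_d(\bu)=\sum_{\bk}\N_d(\bk)\,u_1^{k_1}u_2^{k_2}u_3^{k_3},\qquad a=u_1+u_2+u_3,\qquad b=u_1u_2+u_1u_3+u_2u_3 .
\]

Zograf \cite{Z} proved that the generating function of dessins is the unique solution of an evolution equation and satisfies the KP hierarchy. This gives an algorithm for computing $\N_d(\bk)$ and $\widetilde G_{d,g}$. The algorithm was then reduced to a single recursion.

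\begin{thm}\label{KZ}{\rm (Kazarian--Zograf, \cite[Section 2.1]{KZ})}
With $f_d=0$ for $d\leq0$, we have
\begin{align}\label{rec}
(d+1)f_d=(2d-1)af_{d-1}-(d-2)a^2f_{d-2}+P_d ,
\end{align}
where $P_1=2u_1u_2u_3$ and, for $d\geq2$,
\[
P_d=(d-2)\bigl(4b+(d-1)^2\bigr)f_{d-2}+\sum_{i=1}^{d-3}(4+6i)(d-2-i)f_if_{d-2-i}.
\]
\end{thm}

Later work has produced equations with more parameters \cite{CD,BD} and further recursions \cite{Bo}. For fixed $g$ the generating functions are rational after a change of variables \cite{CF,KZ2}, so the asymptotics as $d\to\infty$ follows by singularity analysis. Much less is known when $g$ grows with $d$. Budzinski and Louf counted triangulations up to a subexponential factor \cite{BL1}, and studied local limits of bipartite maps \cite{BL2}. True asymptotic equivalents were obtained from {\em linear} recursions, for maps with one face \cite{EFLW} and for one-part monotone Hurwitz numbers \cite{BaL}. See \cite{WP} for the analogous problem for Weil--Petersson volumes. We are not aware of an asymptotic equivalent, with genus proportional to size, for a family of maps governed by a quadratic recursion such as (\ref{rec}).

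In this paper we solve (\ref{rec}) asymptotically. That large orders are governed by an exponentially small ``instanton'' term is a familiar principle in physics, see \cite{MSW}. We make it rigorous and uniform in the parameters using progressive paths, as in \cite{O}, and the Cauchy--Heine integral.

\section{Counting problem}

For $\al=(\al_1,\al_2,\al_3)\in(0,\infty)^3$ put $\al_0=\al_1+\al_2+\al_3$, $D_i=\al_i\,\partial/\partial\al_i$, and
\begin{gather*}
S=\coth\al_1+\coth\al_2+\coth\al_3-\coth\al_0,\\
\sigma=\prod_{1\leq i<j\leq3}\sinh(\al_i+\al_j),\qquad M=\det(D_iD_j\log S)_{i,j=1}^3 .
\end{gather*}
Let $\G^*(u)=\G(u)\sqrt{u/2\pi}\,(e/u)^u$. By Stirling's formula $\G^*(u)\geq1$ and $\G^*(u)\to1$ as $u\to\infty$. Our main results are the following two theorems.

\begin{thm}\label{main}
For $g\geq2$ and $k_i\geq1$ the system
\begin{align}\label{saddle}
k_i=-d\,D_i\log S,\qquad i=1,2,3,
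\end{align}
has a unique positive solution $\al$, and $M>0$ there. Fix $\varepsilon>0$. As $g\to\infty$,
\begin{align}\label{asym}
\N_d(\bk)\sim\Bigl(\frac2\pi\Bigr)^{3/2}\frac{d!\;S^d}{4^g\,\sigma\sqrt{dM}}\;\prod_{i=1}^3\frac{\al_i^{k_i+1}}{k_i!\;\G^*(k_i/2\al_i)}
\end{align}
uniformly over all $d,\bk$ such that $g\geq\varepsilon d$ or $\min k_i\geq\varepsilon d$.
\end{thm}

\begin{thm}\label{total}
The function $h(\al)=3\al(\coth3\al-\tanh\al)$ decreases from $1$ to $0$ on $(0,\infty)$. For $g\geq 2$ put $n=d+2-2g$ and define $\al$ by $h(\al)=n/d$. As $g\to\infty$, uniformly in $d\geq2g+1$,
\begin{align}\label{asymG}
\widetilde G_{d,g}\sim\frac{d!\,(6\al)^n}{n^3(n-3)!}\left(\frac{4\cosh^3\al}{\sinh3\al}\right)^{d}\frac{\sqrt{3\al/(d\,|h'(\al)|)}}{(2\pi)^{3/2}\sinh3\al\,\cosh\al\;\G^*(n/6\al)^3}\;.
\end{align}
\end{thm}

Sections 3 and 4 give the asymptotics of the polynomials $f_d$, and Section 5 extracts their coefficients. The letters $c,C$ denote positive constants that may change from line to line.

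We need two preliminary facts. First, (\ref{rec}) can be solved for $f_d$:
\begin{align}\label{pos}
f_d=\sum_{j=1}^d\frac{(d-j+1)(d+j)}{2d(d+1)}\,a^{d-j}P_j .
\end{align}
Indeed, $a^d$ and $a^d/d(d+1)$ solve the homogeneous recursion. In particular, $f_d$ is a polynomial in $a$, $b$ and $u_1u_2u_3$ with non-negative coefficients. The second fact will fix the constant in our formulas.

\begin{lemma}\label{fixed}
For fixed $u_i>0$ and $d\to\infty$ we have $d\,f_d\sim\G(d+a)/\prod_i\G(u_i)$.
\end{lemma}

\begin{proof}
Write $\exp\sum f_ds^d/d=\sum Z_ds^d$. By the Frobenius formula,
\[
Z_d=d!\sum_{|Y|=d}\frac{s_Y(u_1)s_Y(u_2)s_Y(u_3)}{\dim Y},\qquad s_Y(u)=\frac{\dim Y}{d!}\prod_{(i,j)\in Y}(u+j-i),
\]
where $Y$ runs over Young diagrams. The Cauchy identity gives $\sum_Y s_Y(u)^2=\binom{u^2+d-1}{d}$, so $\sum_Y\prod_i|s_Y(u_i)|=O(d^C)$.

For fixed $m$, diagrams whose first row and first column both have length at most $d-m$ satisfy $\dim Y\geq c_md^m$ \cite{EFP}. They are negligible if $m$ is large. Boundedly many diagrams remain. Those with first row $d-i$ have $\dim Y\asymp d^i$ and $s_Y(u)=O(d^{u-1})$, while their transposes have $s_Y(u)=O(d^{-u-1})$. So the one-row diagram dominates, and $Z_d\sim d!\,d^{a-3}/\prod\G(u_i)$. Finally, $0\leq Z_d-f_d/d\leq\sum_{0<j<d}Z_jZ_{d-j}=o(Z_d)$.
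\end{proof}

\section{Genus zero}

Put $H(x)=\sum f_dx^{-d}$, $W=-H'$, and
\[
Q=x-a-4W,\qquad T=H+(x-a)W-2W^2,\qquad \Pi(W)=W\prod_i(W+u_i).
\]
Comparing coefficients of $x^{1-d}$ shows that (\ref{rec}) is equivalent to $(x\partial_x)^2W=E$, where
\begin{align}\label{ode}
E=QT-2\Pi'(W)=QH+\bigl((x-a)^2-4b\bigr)W-6xW^2-2u_1u_2u_3 .
\end{align}
Following Arqu\`es \cite{A}, define power series $p_1,p_2,p_3$ in $1/x$ without constant term by
\begin{align}\label{p}
p_i(1-p_j-p_k)=u_i/x,\qquad\{i,j,k\}=\{1,2,3\}.
\end{align}
Put
\begin{gather*}
\kappa=1-p_1-p_2-p_3,\qquad\la=\sqrt{\kappa^2-4p_1p_2p_3},\qquad t=x\la,\\
H_0=x^2\kappa\,p_1p_2p_3,\qquad W_0=xp_1p_2p_3 .
\end{gather*}
From now on $Q$ and $T$ are evaluated at $(H_0,W_0)$. We have $W_0+u_i=xp_i(1-p_j)(1-p_k)$, and substitution gives, at $(H_0,W_0)$,
\[
T=2x^2\prod_ip_i(1-p_i),\qquad T^2=4\Pi(W_0),\qquad E=0,\qquad \partial E/\partial W=t^2 .
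\]
Differentiating the second and third identities gives $H_0'=-W_0$ and $W_0'=-T/t^2$. Hence $T'/T=-Q/t^2$. We shall also use
\[
T^*=\frac{T}{2u_1u_2u_3}=\frac1x\prod_i\frac{1-p_i}{1-p_j-p_k}\;.
\]

The series $p_i$ have non-negative coefficients. So does the series $\omega$ defined by $\omega=p_1p_2p_3/(\kappa-\omega)$, and $\la=\kappa-2\omega$. Therefore
\begin{align}\label{lam}
\la=1-\sum_{j\geq1}\la_j(\bu)x^{-j},\qquad\la_1=a,\quad\la_2=2b,
\end{align}
where $\la_j$ is a homogeneous polynomial of degree $j$ with non-negative coefficients.

Let $\bu\geq0$, $x>0$ and $\PP=\{\bp\geq0:\kappa>2\sqrt{p_1p_2p_3}\}$. The Jacobian of the left side of (\ref{p}) is $\la^2$. Suppose (\ref{p}) has a solution in $\PP$. Monotone iteration shows that the series converge to a solution that is no larger. The two solutions coincide, because the map is quadratic and its Jacobian at their midpoint is non-zero.

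So the set of such $\bu/x$ is relatively open in $[0,\infty)^3$ and stable under decreasing coordinates. It is therefore given by $x>x_c(\bu)$, where $x_c\geq a$ is continuous and homogeneous of degree one. On $(x_c,\infty)$ the function $t$ increases from $0$ to $\infty$, with $t'\geq1$. For complex $x$ with $|x|>x_c$ we have
\begin{align}\label{ineq}
|p_i+p_j|<1,\qquad |1-\kappa|<1,\qquad4|p_1p_2p_3|<|\kappa|^2,\qquad|1-\la|<1 .
\end{align}

Suppose that all $u_i>0$. Then the coefficients of $x^{-1}$ and $x^{-2}$ in $p_i$ and $1-\la$ are positive. So (\ref{ineq}) also holds for $|x|=x_c$, $x\neq x_c$, and $p_i,\la$ continue analytically across these points. To study $x=x_c$, put $y=\kappa\sqrt x/2$. Then
\[
\sqrt x\,p_i=\sqrt{y^2+u_i}-y,\qquad\sqrt x=\sum_i\sqrt{y^2+u_i}-y,\qquad\la^2=\frac12\,\frac{d\sqrt x}{dy}\prod_i(\kappa+2p_i).
\]
Here $\sqrt x$ is a strictly convex function of $y$ with a non-degenerate minimum. Hence the $p_i$ are analytic functions of $\sqrt{x-x_c}$, and
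\begin{align}\label{crit}
\la=C(x-x_c)^{1/4}\bigl(1+O(|x-x_c|^{1/2})\bigr).
\end{align}
Equivalently, $x=x_c+C't^4+\dots$ is analytic in $t^2$ and $\bu$, with $C'>0$.

\begin{lemma}\label{pick}
If $\bu\geq0$, $\im x>0$ and $|x|>x_c$, then $\im t>0$. If all $u_i>0$, the same holds for $|x|=x_c$.
\end{lemma}

\begin{proof}
Let $\phi=\arg x$ and $\psi=\pi-\phi$. The iteration $p_i\mapsto u_i/x(1-p_j-p_k)$, started at zero, keeps each $-p_i$ in the convex cone $0\leq\arg\leq\psi$. We use that $|\arg(1+\rho e^{\I\beta})|<|\beta|/2$ for $0\leq\rho<1$ and $\beta\neq0$. By (\ref{ineq}), the angles $\vartheta=\arg\kappa$ and $\vartheta_i=\arg(1-p_j-p_k)$ lie in $[0,\psi/2]$. Moreover $\vartheta_i\leq\vartheta$, since $\kappa=(1-p_j-p_k)-p_i$ and $\arg(-p_i)=\psi-\vartheta_i\geq\vartheta_i$.

Now $\la^2=\kappa^2(1+\rho e^{\I\beta})$ with $\rho<1$ and $\beta=\pi-3\phi-\sum\vartheta_i-2\vartheta<\pi$. Therefore
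\[
2\arg\la\geq\min\bigl(2\vartheta,\,2\vartheta+\tfrac\beta2\bigr)\geq\min\bigl(0,\tfrac\pi4-\tfrac54\phi\bigr)>-2\phi .
\]
On the other hand, $\beta+2\pi=3\psi-\sum\vartheta_i-2\vartheta>0$. Hence $2\arg\la<2\vartheta+(\beta+2\pi)/2\leq\vartheta+\frac32\psi\leq2\psi$. So $0<\arg t<\pi$.
\end{proof}

We now introduce the variables $\al_i$. For $\bu>0$ and $x>x_c$ put $c_i=\coth\al_i=(\kappa+2p_i)/\la$ and $c_0=\kappa/\la$. Then
\[
c_1+c_2+c_3-c_0=2/\la,\qquad\prod_i(c_i-c_0)=(c_0^2-1)(c_1+c_2+c_3-c_0).
\]
The second identity is the addition formula $c_0=\coth\al_0$. Thus
\begin{align}\label{par}
\la=\frac2S,\qquad p_i=\frac{c_i-c_0}{S},\qquad\frac{u_i}x=\frac{c_i^2-c_0^2}{S^2}=\frac12\frac{\partial\la}{\partial\al_i}\;.
\end{align}
Conversely, (\ref{par}) sends every positive $\al$ to a point of $\PP$. Explicitly,
\[
p_i=\frac{\sinh\al_j\sinh\al_k}{\sinh(\al_i+\al_j)\sinh(\al_i+\al_k)},\qquad S=\frac{\sigma}{\prod_{i=0}^3\sinh\al_i},
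\]
and a direct computation gives
\begin{align}\label{ids}
xT=\frac{t^3}{4\sigma},\qquad\det\Bigl(\frac{\partial p_i}{\partial\al_j}\Bigr)=-\frac{\la^2}{\sigma}\;.
\end{align}

Put $A(x)=\int_{x_c}^x\la\,dx$. By (\ref{par}), the differential of $t-2\sum u_i\al_i$ is $\la\,dx-2\sum\al_i\,du_i$. This function vanishes at $x_c$, so it equals $A$. Since $e^{-2\al_i}\sim u_i/x$ as $x\to\infty$, we get
\begin{align}\label{A}
A=t-2\sum u_i\al_i=x-a\log x+\sum(u_i\log u_i-u_i)+B(x),
\end{align}
where $B(x)=\int_x^\infty(1-a/x-\la)\,dx$. Unlike $A$, the function $B$ is holomorphic in $\bu$ also where some $u_i$ vanish.

Let $x_d$ be the root of $t(x)=d$, and put
\[
\Psi=\Psi_d(\bu)=\max_{x>x_c}\bigl(d\log x-A(x)\bigr)=d\log x_d-A(x_d)=\int_0^d\log x_\tau\,d\tau .
\]
With $\al$ taken at $x=x_d$, we have
\begin{align}\label{grad}
u_i\,\partial\Psi/\partial u_i=2u_i\al_i=-d\,D_i\log S .
\end{align}
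Let $\Sigma$ be the Hessian of $\Psi$ in the variables $\log u_i$.

\begin{lemma}\label{hess}
The matrix $\Sigma$ is positive definite, and at $x=x_d$
\begin{align}\label{jac}
t'\det\Sigma=\sigma M\prod_i\frac{u_i}{\al_i}\;.
\end{align}
If some $u_i$ vanish, the Hessian in the remaining variables is positive definite.
\end{lemma}

\begin{proof}
The number $x_\tau$ is defined by $\tau/x+\sum\la_j(\bu)x^{-j}=1$. Regard the terms $\mathrm{const}\cdot\bu^{\mathbf m}x^{-j}$ on the left as probabilities. Replace $u_i$ by $u_ie^{s\xi_i}$, and let $\rho=\partial_s\log x_\tau$. Differentiating twice gives
\[
\partial_s^2\log x_\tau=\frac{\mathbb E(\xi\cdot\mathbf m-j\rho)^2}{\mathbb E\,j}\geq\frac{\tau\rho^2+\sum u_i(\xi_i-\rho)^2}{x_\tau\,\mathbb E\,j}\;.
\]
Integration over $\tau$ proves positivity.

For (\ref{jac}), put $k_i=2u_i\al_i$ and compute the Jacobian $\partial(t,\bk)/\partial(x,\al)$ in two ways. Passing through the coordinates $(t,\al)$ gives $-\la t^3M/\prod\al_i$. Passing through $(x,\bu)$ and $(t,\bu)$ gives $x^3\la^2\cdot(-\la^2/\sigma)\cdot t'\cdot\det\Sigma/\prod u_i$, by (\ref{ids}).
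\end{proof}

\section{Integral representation}

We consider sequences $(d,\bu)$ with $d\to\infty$ and $u_i\geq1/d$, of one of two types:
\begin{itemize}
\item[(H)] $\bu/d\to\bu^0\in[0,\infty)^3$;
\item[(L)] $a/d\to\infty$, \ $d^5/a^4\to\infty$, \ $\bu/a\to\bu^0\in(0,\infty)^3$.
\end{itemize}
They will correspond to high and low genus. Define
\[
\Phi(\bz)=\frac{\sqrt{2\pi}}{d^{3/2}}\left(\frac{xT^*}{t'}\right)^{1/2}\frac{x^{d+a}e^{-x-B(x)}}{\G(z_1)\G(z_2)\G(z_3)},
\]
where all quantities are taken with parameters $\bz$ at $x=x_d(\bz)$. For positive $\bu$, formulas (\ref{ids}) and (\ref{A}) give
\begin{align}\label{Phi}
\Phi(\bu)=\frac{e^\Psi}{2\pi\sqrt{8\sigma t'}\,\prod_i\G^*(u_i)}\;.
\end{align}

\begin{prop}\label{fd}
In case {\rm(L)} we have $f_d(\bu)\sim\Phi(\bu)$. In case {\rm(H)} there is a complex neighborhood $U$ of $\bu^0$ such that, uniformly for $\bz/d\in U$,
\[
f_d(\bz)=\bigl(1+O(1/d)\bigr)\Phi(\bz)+O\bigl(e^{\Psi(\bu)-cd}\bigr)
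\]
if $\bu^0\neq0$. If $\bu^0=0$, the term $(-1)^d(1+O(1/d))\Phi(-\bz)$ must be added on the right.
\end{prop}

\begin{proof}
Put $\hbar=1/d$ in case (H) and $\hbar=1/a$ in case (L). Rescale $x,\bu,\bz,W$ by $\hbar$ and $H$ by $\hbar^2$, keeping the same letters. The equation becomes $\hbar^2(x\partial_x)^2W=E$.

In case (H), $x_c$ means $x_c(\bu^0)$, and we fix $R>x_c$ close to $x_c$. In case (L) put $\delta=(x_d-x_c)/10$ and $R=x_c+\delta$; by (\ref{crit}), $\delta\asymp(d\hbar)^4$.

\smallskip
{\em Step 1: a domain.} Call a path {\em descending} if $\re(\la\,dx)\leq-c|\la\,dx|$ along it. Consider the arc $x=\rho\,e^{\I\phi-\beta\sin\phi}$ with a small fixed $\beta>0$. Away from $x_c$,
\[
\re\Bigl(\la\,\frac{dx}{d\phi}\Bigr)=-\im t(\rho e^{\I\phi})-\beta\cos\phi\,\re t+O(\beta|\sin\phi|).
\]
This is negative on $[0,\pi]$. Away from the endpoints we use Lemma \ref{pick}. Near the endpoints the second term is at most $-c\beta$.

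In case (H) take $x_c<\rho e^{-\beta}<\rho e^\beta<R$, and let $-\phi_0\leq\phi\leq\pi+\phi_0$ with $\phi_0>0$ small. Complete the arc by the two radial rays at its ends. The resulting curve is descending for all $\bz$ in a small complex neighborhood $U$ of $\bu^0$.

In case (L) take $\rho=x_c$ and $\phi_0=0$, and then translate the curve by $\delta$. Near $x_c$ the arc has direction close to $\pi/2+\arctan\beta$, and (\ref{crit}) gives $\arg\la=\frac14\arg(x-x_c)+o(1)$. So this curve is descending too, uniformly in $\delta$.

Let $\Omega$ be the closed region above the curve. It contains the set $|x|\geq R$, $-\phi_0\leq\arg x\leq\pi+\phi_0$. By (\ref{ineq}) and (\ref{crit}), $|\arg\la|\leq\pi/2-c$ on $\Omega$, so leftward horizontal lines are descending. Thus every point of $\Omega$ lies on a descending path from the right infinity to the left one: from the point, move horizontally in each direction, and follow the boundary if it is met.

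Put $r=|x-x_c|$, $q=Q/t^2$, and
\[
\mu=\frac{\hbar^2}{r^2|x|^2},\qquad\nu=\frac{\hbar}{r|\la|}\;.
\]
On $\Omega$ we have $|\la|\asymp\min(r,1)^{1/4}$ and $|T^*|\asymp1/|x|$. The functions $q$, $t'/t$, $\la'/\la$ are $O(1/r)$, and $\hbar^2(x\partial_x)^2W_0/t^2=O(\mu)$. Finally, $\sup\nu$ is $O(\hbar)$ in case (H) and $O(\hbar\delta^{-5/4})$ in case (L). In both cases it tends to zero.

\smallskip
{\em Step 2: analytic solutions.} Write $H=H_0+\eta$ and $W=W_0+\omega$, and put
\[
\psi=\hbar\omega'/\la,\qquad y_\pm=\omega\pm\psi,\qquad\zeta=\eta+\hbar\psi/\la,\qquad m=q+t'/t .
\]
The differential equation, together with $\eta'=-\omega$, is equivalent to
\begin{align}
\hbar y_\pm'&=\pm\la(y_\pm+q\zeta+\varrho)\mp\hbar m\psi,\nonumber\\
(T^*\zeta)'&=T^*\bigl(\varrho-\hbar(m+\la'/\la)\psi/\la\bigr),\label{sys}\\
\varrho&=-\bigl(\hbar^2(x\partial_x)^2W_0+4\eta\omega+6x\omega^2\bigr)/t^2 .\nonumber
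\end{align}
We solve $\hbar y'=\pm\la(y+G)$ by integrating $\la Ge^{\mp A/\hbar}$ from the right (respectively left) infinity along the paths of Step 1. Since $|d\log\mu|\leq C\nu|\la\,dx|/\hbar$, we get $y=O(\mu)$ whenever $G=O(\mu)$. We solve the equation for $\zeta$ by integrating from infinity along an outward ray, on which $r(x')\asymp r(x)+|x'-x|$. A right side $T^*O(\mu)$ then gives $\zeta=O(r\mu)$.

Take holomorphic $(y_\pm,\zeta)$ on $\Omega$ with norm $\sup(|y_+|+|y_-|+|\zeta|/r)/\mu$ at most $K$. Compute a new $\zeta$ first, and then use it to compute new $y_\pm$. The first term of $\varrho$ is $O(\mu)$, and its quadratic terms are $O(K^2\nu^2\mu)$. The terms $\hbar m\psi/\la$ and $\hbar\la'\psi/\la^2$ are $O(K\nu\mu)$. So for a large fixed $K$ this map sends the ball to itself and has Lipschitz constant $O(\sup\nu)$.

We obtain a solution $W_+=W_0+O(\mu)$ on $\Omega$, and likewise a solution $W_-$ on the mirror image of $\Omega$. In case (H) both are holomorphic in $\bz$.

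\smallskip
{\em Step 3: the jump.} Let $\ell_\pm$ be radial rays starting on $|x|=R$, with $|\arg(\pm x)|\leq\phi_0$. On them the difference of the two solutions satisfies the linear system obtained from (\ref{sys}) by replacing $\varrho$ with an expression $O(\nu^2)\,\omega+O(\nu^2)\,\eta/r$.

Put $w=(T^*/t)^{1/2}e^{-A/\hbar}$, so that $w'/w=-\la/\hbar-m/2$. On $\ell_+$ we look for a solution
\[
y_-=wY_-,\qquad y_+=w\nu Y_+,\qquad\zeta=wr\nu^2Y_0
\]
with bounded $Y$ and $Y_-(\infty)=1$. Integrating all three equations from infinity gives
\[
Y_-=1+O(\nu)\|Y\|,\qquad |Y_+|+|Y_0|\leq C\|Y_-\|+O(\nu)\|Y\| .
\]
Here we used $Y_-'=O(\nu/r)\|Y\|$ and the fact that $|w|$ decays at rate at least $c|\la|/\hbar=c/(r\nu)$. By contraction such a solution exists, and it has $\omega=\frac12w(1+O(\nu))$.

The difference of our two solutions is a multiple of this one. Indeed, subtract the multiple that makes $y_-$ vanish at the start of $\ell_+$. What remains has finite norm. It satisfies the homogeneous integral equations of Step 2, with $y_-$ integrated from the start of the ray, and so it is zero.

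The ray $\ell_-$ is treated in the same way. Hence $J=(W_+-W_-)/2\pi\I$ satisfies
\begin{align}\label{jump}
J=K_\pm\,(T^*/t)^{1/2}e^{\mp A/\hbar}\bigl(1+O(\nu)\bigr)\quad\text{on }\ell_\pm .
\end{align}
By Lindel\"of's theorem on bounded functions in a sector, $K_\pm$ does not depend on the direction of the ray.

\smallskip
{\em Step 4: the constant.} Apply Cauchy's formula to the function equal to $W_\pm$ on the two parts of $\{|x|>R\}\setminus(\ell_+\cup\ell_-)$. Since $J$ decays exponentially, this function has an asymptotic expansion in powers of $1/x$, starting with $x^{-2}$. The expansion solves the differential equation formally, so it is the series $W$. Thus, with suitable orientations of the rays,
\begin{align}\label{cauchy}
j\,\hbar^{j+2}f_j=\int_{\ell_+}Jx^jdx+\int_{\ell_-}Jx^jdx+\frac1{2\pi\I}\oint_{|x|=R}W_\pm x^jdx,\qquad j\geq1 .
\end{align}
Fix $\hbar$ and positive parameters, and let $j\to\infty$. In the original variables the integral over $\ell_+$ is asymptotic to a constant times $\G(j+a)$, and the other terms are $O(\G(j-a))$. By Lemma \ref{fixed}, in the original variables the integrand on $\ell_+$ is $x^j$ times
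\begin{align}\label{J}
\frac{(T^*/t)^{1/2}\,x^ae^{-x-B(x)}}{\G(z_1)\G(z_2)\G(z_3)}\,\bigl(1+O(\nu)\bigr).
\end{align}
In case (H) the constant factor is holomorphic in $\bz$, so (\ref{J}) holds on all of $U$. If $\bu^0=0$, then $U$ also contains negative parameters. Since $f_j(-\bz)=(-1)^jf_j(\bz)$, the same argument shows that the contribution of $\ell_-$ is given by the same formula with $\bz$ replaced by $-\bz$, times $(-1)^j$.

\smallskip
{\em Step 5: Laplace's method.} Take $j=d$. The phase $d\log x-A/\hbar$ is strictly concave for real $x>x_c$, with second derivative $-t'/(\hbar x)$ at $x_d$.

In case (H) draw $\ell_+$ through $x_d(\bz)$. For small $U$ the real part of the phase along $\ell_+$ has its only maximum there. So $\ell_+$ contributes $\Phi(\bz)(1+O(1/d))$ to $f_d$. The circle contributes $O(R^d)$ to (\ref{cauchy}), which is exponentially smaller than the maximum at $\bu^0$ when $R$ is close to $x_c$.

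If $\bu^0=0$, the ray $\ell_-$ is handled by symmetry. If $\bu^0\neq0$, we use $J=O(\mu)$ at the start of $\ell_-$. Then (\ref{jump}) gives
\begin{align}\label{neg}
|J(-y)|\leq C\hbar^2\exp\Bigl(-\hbar^{-1}\re\int_R^y\la(-y')\,dy'\Bigr).
\end{align}
At $\bu^0$ we have $\la(-y)\geq\la(y)+2a/y$ by (\ref{lam}), and $x_d>x_c$. So this contribution is also exponentially smaller when $R$ is close to $x_c$ and $U$ is small.

In case (L) put $x=x_c+10\delta y$ and $L=2d\delta/x_c$, so that $L\to\infty$. By (\ref{crit}), the phase equals $d\log x_c+L(5y-4y^{5/4}+o(1))$ locally uniformly in $y$, together with two derivatives. Concavity controls the tails. So $\ell_+$, on which $y\geq1/10$, contributes $\Phi(\bu)(1+o(1))$ to $f_d$. In (\ref{cauchy}) this term has size $\hbar^2\delta^{-1}x_c^de^{(1+o(1))L}$.

The other terms are $O(\hbar^2\delta^{-1}R^d)$. For $W_\pm-W_0$ this follows from the bound $O(\mu)$. For $W_0$, integrate by parts twice and use $W_0''=O(r^{-3/2})$. For $\ell_-$ use (\ref{neg}) and $d\hbar\to0$. Since $R^d=x_c^de^{(1/2+o(1))L}$, these terms are negligible.
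\end{proof}

\section{Extraction of coefficients}

We return to the original variables. The following two lemmas bound $f_d$ on the torus $z_i=u_ie^{\I\theta_i}$.

\begin{lemma}\label{decayH}
In case {\rm(H)} with $\bu^0\neq0$, suppose that $|\bz-\bu|$ and $|\bz+\bu|$ are at least $c_1d$. Then $|f_d(\bz)|\leq e^{-c\sqrt d}f_d(\bu)$.
\end{lemma}

\begin{proof}
Take the radius $R\asymp d$ from the preceding proof, and put
\[
V(y)=\min\Bigl(A(y),\int_R^y\la(-y')\,dy'\Bigr),\qquad\Theta(j)=\max_{y\geq R}\bigl(j\log y-V(y)\bigr).
\]
By (\ref{cauchy})--(\ref{neg}), $f_j(\bu)\leq d^Ce^{\Theta(j)}$ for all $j\leq d$. The function $\Theta$ is convex, and it equals $j\log R$ for $0\leq j\leq cd$. For $(1-c)d\leq j\leq d$ it equals $\Psi_j$, by Step 5. In that range $\Theta'\geq\log R+c$ and $f_j(\bu)\geq d^{-C}e^{\Theta(j)}$. Convexity therefore gives, for $j$ in a slightly smaller range,
\begin{align}\label{conv}
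\Theta(i)+\Theta(j-i)\leq\Theta(j)-c\sqrt d\qquad(\sqrt d\leq i\leq j-\sqrt d).
\end{align}

Expand $f_j$ by (\ref{pos}). In the term $\frac{(j-2)(j-1)^2}{j+1}f_{j-2}$ expand $f_{j-2}$ once more. This writes $f_j$ as a sum of $O(d^2)$ terms. Each is a positive multiple of a monomial in $a,b$ times one or two of the $f_i$. Two of the terms combine into
\[
(\beta_1j^2+\beta_2a^2)\,j^2f_{j-4},\qquad\beta_1\to1,\quad\beta_2\to3 .
\]
At $\bu$ this is at least $cf_j$, by Proposition \ref{fd}. The hypothesis gives $|a(\bz)\pm a(\bu)|\geq cd$. So at $\bz$ the modulus of $\beta_1j^2+\beta_2a^2$ drops by a factor $1-c$.

Next consider the terms in which all $f_i$ have $i<j-\sqrt d$. Since $a\leq R$ and $\Theta$ is superadditive, (\ref{conv}) bounds their sum by $e^{-c\sqrt d}f_j(\bu)$. Hence the ratios $\rho_j=|f_j(\bz)|/f_j(\bu)\leq1$ satisfy
\[
\rho_j\leq(1-c)\max_{j-\sqrt d\leq i<j}\rho_i+e^{-c\sqrt d},\qquad(1-c)d\leq j\leq d .
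\]
Iterating $c\sqrt d$ times proves the lemma.
\end{proof}

In case (L), the expansion of $x$ in $t^2$ following (\ref{crit}) gives
\begin{align}\label{PsiL}
\Psi=d\log x_c(\bu)+d^5a^{-4}\chi(d^2/a^2,\bu/a),
\end{align}
where $\chi$ is analytic and positive near $(0,\bu^0)$. By (\ref{ids}), $\sigma t'$ is a continuous positive function of the same arguments. In particular, $f_d(\bu)\asymp e^\Psi$.

\begin{lemma}\label{decayL}
In case {\rm(L)} put $L=d^5/a^4$ and $\theta_\perp=\max_{i,j}|e^{\I\theta_i}-e^{\I\theta_j}|$. Then
\[
|f_d(\bz)|\leq Cf_d(\bu)\exp\bigl(-cL\sin^2\theta_1-cd\,\theta_\perp^2\bigr).
\]
\end{lemma}

\begin{proof}
Regard $a$, $b$, $u_1u_2u_3$ as independent variables, and apply $\partial_a+\partial_x$ to the equation $(x\partial_x)^2W=E$. The series $\partial_aH-W$ satisfies the linearized equation with the source term $6W^2+2xW''+W'$, whose coefficients are non-negative. Its coefficients thus obey (\ref{pos}), with $P_j$ replaced by its linearization plus the source. By induction they are non-negative. That is, $\partial_af_{j+1}\geq jf_j$ coefficientwise.

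Put $a'=|a(\bz)|$, keep $b$ and $u_1u_2u_3$ at their values at $\bu$, and let $m\leq d$. Taylor's formula gives
\[
f_{d+m}(\bu)\geq\frac{(d(a-a'))^m}{m!}\,f_d\big|_{a'}\geq\frac{(d(a-a'))^m}{m!}\,|f_d(\bz)| .
\]
Also $f_{d+m}(\bu)\leq C(Ca)^mf_d(\bu)$, by (\ref{PsiL}). Take $m=\lfloor cd(1-a'/a)\rfloor$ with $c$ small. Since $1-a'/a\geq c\,\theta_\perp^2$, we get $|f_d(\bz)|\leq Ce^{-cd\theta_\perp^2}f_d(\bu)$. As $L=o(d)$, this settles the case $\theta_\perp\geq c$.

For small $\theta_\perp$ we have $|b(\bz)|\geq b/2\geq d^2$ and $\arg b(\bz)=2\vartheta$, where $\vartheta=\theta_1+O(\theta_\perp)$. Put $v^2=\max(\cos^2\vartheta,\frac12)$. For $j\leq d$,
\[
|4b(\bz)+(j-1)^2|\leq4b+v^2(j-1)^2 .
\]
Each use of the summand $(j-1)^2$ in (\ref{pos}) raises the genus by one. By induction, $|f_d(\bz)|\leq v^{d+2}f_d(\bu/v)$. By (\ref{PsiL}) this is at most $Ce^{-cL\sin^2\vartheta}f_d(\bu)$. The geometric mean of the two bounds gives the lemma.
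\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $S\geq\coth\al_i\geq\max(1,1/\al_i)$ and $\sum k_i<d$. So the function $d\log S+\sum k_i\log\al_i$ attains its minimum, and (\ref{saddle}) has a solution. Given a solution, put $u_i=k_i/2\al_i$. By (\ref{par}), (\ref{A}) and (\ref{grad}),
\begin{align}\label{values}
x_d=dS/2,\qquad u_i\,\partial\Psi/\partial u_i=k_i,\qquad A(x_d)=2g-2 .
\end{align}
Lemma \ref{hess} now gives uniqueness and $M>0$.

It suffices to prove (\ref{asym}) along a subsequence of any given sequence. If $\bu/d$ is bounded, we may assume (H); the bound $u_i\geq1/d$ is checked below. Otherwise we may assume $a/d\to\infty$. Then
\[
2g-2\leq\la(x_d)(x_d-x_c)\leq d^2/a=o(d),
\]
so the hypothesis forces $\min k_i\geq\varepsilon d$. Since $k_i=d\al_i(c_i^2-c_0^2)/S\leq d/(\al_iS)$, we get $1\leq\al_iS\leq1/\varepsilon$. So the $u_i$ are comparable to each other. By (\ref{crit}), $g\asymp d^5/a^4$, and we may assume (L).

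We claim that in both cases
\begin{align}\label{llt}
\frac{\N_d(\bk)\,\bu^{\bk}}{\Phi(\bu)}=\int_{[-\pi,\pi]^3}\frac{f_d(\bz)}{\Phi(\bu)}\,\frac{e^{-\I\bk\cdot\theta}\,d\theta}{(2\pi)^3}\sim\frac{2}{\sqrt{\det(2\pi\Sigma)}\,\prod_i\G^*(k_i)}\;.
\end{align}
The integrand is invariant under $\bz\mapsto-\bz$, which accounts for the factor $2$.

\smallskip
{\em Case} (L). Let $\mathbf K$ be the random vector taking the value $\bk'$ with probability $\N_d(\bk')\bu^{\bk'}/f_d(\bu)$. Perturb $\log\bu$ by $s_1(1,1,1)+(0,s_2,s_3)$. The function $\log x_c$ is linear in $s_1$. So by (\ref{PsiL}), derivatives of $\Psi$ of orders two and three are $O(g)$ if they involve $s_1$, and $O(d)$ otherwise.

Apply Proposition \ref{fd} with $s_1=O(g^{-1/2})$ and $s_2,s_3=O(d^{-1/2})$. Along a subsequence, the Laplace transform of
\[
\Bigl(\frac{K_1+K_2+K_3-n}{\sqrt g},\ \frac{K_2-k_2}{\sqrt d},\ \frac{K_3-k_3}{\sqrt d}\Bigr)
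\]
converges to that of a centered Gaussian vector. Its covariance is the limit of the correspondingly normalized matrix $\Sigma$. Hence the characteristic functions converge too. Lemma \ref{decayL} shows that the limit is non-degenerate, and it provides an integrable majorant. Dominated convergence gives (\ref{llt}).

\smallskip
{\em Case} (H). By homogeneity,
\begin{gather*}
\Phi(\bz)=\sqrt{2\pi}\,d^{d-3/2}e^{-d}\,\Xi(\bz/d)\,e^{d\Lambda(\bz/d)}\prod_i\frac{d^{z_i}}{\G(z_i)},\\
\Psi=d\log\frac de+d\Lambda(\bu/d)+\sum_iu_i\log\frac{ed}{u_i},
\end{gather*}
where $\Xi\neq0$ and $\Lambda$ are holomorphic on $U$ and independent of $d$. Thus
\[
k_i=u_i\bigl(\log(d/u_i)+\partial_i\Lambda(\bu/d)\bigr).
\]
Let $I=\{i:u_i^0>0\}$, and let $\Sigma_I$ be the corresponding block of $\Sigma$. For $i\in I$ we have $k_i\asymp d$, and $\Sigma_I/d$ has a positive definite limit by Lemma \ref{hess}. For $j\notin I$, the inequality $k_j\geq1$ gives $u_j\geq c/\log d$, and then $u_j(1+\log^+(1/u_j))=o(k_j)$. Differentiating the formula for $k_i$ shows that
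\[
\det\Sigma\sim\det\Sigma_I\prod_{j\notin I}k_j .
\]

By Proposition \ref{fd} and Lemma \ref{decayH}, up to negligible errors the integral in (\ref{llt}) is twice the integral of $(1+O(1/d))\,e^{-\I\bk\cdot\theta}\Phi(\bz)/\Phi(\bu)$ over the following set: $|\theta_i|\leq c$ for $i\in I$, and $\theta_j$ arbitrary for $j\notin I$. When $I$ is empty, the factor $2$ comes from the second term in Proposition \ref{fd}.

For $j\notin I$ write
\[
\frac{d^{z_j}/\G(z_j)}{d^{u_j}/\G(u_j)}=e^{\I\theta_j}\Bigl(\frac d{u_j}\Bigr)^{z_j-u_j}\gamma_j,\qquad\gamma_j=u_j^{z_j-u_j}\,\frac{\G(1+u_j)}{\G(1+z_j)}\;.
\]
Use Stirling's formula if $u_j\geq1$ and Taylor's formula if $u_j\leq1$. The derivative of $\log\gamma_j$ at $\theta_j=0$ is imaginary, bounded, and $o(k_j)$. Its second derivative is $o(k_j)$ for $|\theta_j|\leq\pi/2$. For the remaining $\theta_j$ we have $|\gamma_j|\leq e^{o(k_j)}$. Hence $|\gamma_j|\leq\exp(o(k_j)\theta_j^2)$ everywhere, and $\gamma_j\to1$ for $\theta_j=O(k_j^{-1/2})$.

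Now expand $d\Lambda(\bz/d)$ to first order in $z_j-u_j$ for $j\notin I$. The remainder is
\[
O\Bigl(\sum_{j\notin I}\sum_iu_iu_j|\theta_i\theta_j|/d\Bigr)=o\Bigl(\sum k_i\theta_i^2\Bigr).
\]
Applying Stirling's formula for $i\in I$, we find that the integrand is
\[
\exp\Bigl(-\tfrac12\theta_I^{T}\Sigma_I\theta_I+O(d|\theta_I|^3)+o\bigl(\textstyle\sum k_i\theta_i^2\bigr)\Bigr)\prod_{j\notin I}\gamma_j\,e^{k_j(e^{\I\theta_j}-1)-\I(k_j-1)\theta_j}
\]
times a bounded factor that tends to $1$ when $\theta_I\to0$.

We may assume that each $k_j$ is constant or tends to infinity. Rescale $\theta_i$ by $k_i^{-1/2}$ and apply dominated convergence. The variables in $I$ give $\det(2\pi\Sigma_I)^{-1/2}$. Each $j\notin I$ gives the Poisson probability
\[
\frac{k_j^{k_j-1}e^{-k_j}}{(k_j-1)!}=\frac1{\sqrt{2\pi k_j}\,\G^*(k_j)}\;.
\]
This proves (\ref{llt}).

\smallskip
Finally, (\ref{jac}) and (\ref{values}) give
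\[
8\sigma t'\det\Sigma=\sigma^2M\prod_i\frac{k_i}{\al_i^2},\qquad e^\Psi\bu^{-\bk}=\Bigl(\frac{dS}{2e}\Bigr)^d\prod_i\Bigl(\frac{2e\al_i}{k_i}\Bigr)^{k_i}.
\]
Substitute these into (\ref{Phi}) and (\ref{llt}), and use $k!=\sqrt{2\pi k}\,(k/e)^k\,\G^*(k)$. The result is (\ref{asym}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{total}]
The number $\widetilde G_{d,g}$ is the coefficient of $z^n$ in $f_d(z,z,z)$. On the diagonal $u_i=u$, $\al_i=\al$ we have
\[
p_i=\frac1{4\cosh^2\al},\qquad\frac S2=\frac{4\cosh^3\al}{\sinh3\al},\qquad\sigma=\sinh^32\al,\qquad u\frac{d\Psi}{du}=6u\al=d\,h(\al).
\]
Put $n=6u\al$ and $\Sigma_1=\sum_{i,j}\Sigma_{ij}>0$. Computing $\partial(t,n)/\partial(x,\al)$ in two ways, as in Lemma \ref{hess}, gives
\begin{align}\label{jac1}
8\sigma t'\,\Sigma_1=-\frac{4n}{3\al}\,h'(\al)\sinh^23\al\,\cosh^2\al .
\end{align}
In particular $h'<0$, and the limits of $h$ are clear.

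Now fix $\al$ by $h(\al)=n/d$ and put $u=n/6\al$. Then $A(x_d)=2g-2$. The three parameters are equal, so every sequence with $g\to\infty$ has a subsequence of type (H) or (L). The proof of (\ref{llt}) applies with one angle in place of three. The only change is in case (H) with $\bu^0=0$. There the three factors $e^{\I\theta_j}$ combine into $e^{3\I\theta}$, and $\Sigma_1\sim n$. In all cases we obtain
\[
\widetilde G_{d,g}\sim\frac{\Phi(u,u,u)}{u^n}\cdot2\sqrt{\frac n{\Sigma_1}}\;\frac{n^{n-3}e^{-n}}{(n-3)!}\;.
\]
Together with (\ref{Phi}), (\ref{jac1}) and $e^\Psi u^{-n}=(dS/2e)^d(6e\al/n)^n$, this gives (\ref{asymG}).
\end{proof}

\section{Applications}

When the genus is proportional to the degree, Stirling's formula simplifies (\ref{asymG}).

\begin{cor}
Let $\theta=(2g-2)/d$ stay in a compact subset of $(0,1)$, and define $\al$ by $h(\al)=1-\theta$. Then, as $d\to\infty$,
\[
\widetilde G_{d,g}\sim C(\theta)\,d^{\,2g-5/2}\,\rho(\theta)^d,
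\]
where
\[
\rho(\theta)=\frac{4\cosh^3\al}{e^\theta\sinh3\al}\Bigl(\frac{6\al}{1-\theta}\Bigr)^{1-\theta},\qquad C(\theta)=\frac{\sqrt{3\al/((1-\theta)|h'(\al)|)}}{(2\pi)^{3/2}\sinh3\al\,\cosh\al}\;.
\]
\end{cor}

At the extreme $d=2g+1$, formulas (\ref{asym}) and (\ref{asymG}) both reduce to $2\,d!/d^2$. This agrees with the classical exact value $2(d-1)!/(d+1)$.

Formula (\ref{asymG}) is reasonably accurate even for small values. For $(d,g)=(12,3)$ and $(13,4)$ its right side is about $1.9\cdot10^9$ and $1.5\cdot10^{10}$. The exact values in \cite[Table 1]{Z} are $1877530740$ and $16497874380$.

\begin{rem}
Together with the fixed genus results \cite{CF,KZ2}, Theorem \ref{total} determines the asymptotics of $\widetilde G_{d,g}$ in every regime. Theorem \ref{main} leaves out the case where $g=o(d)$ and some $k_i=o(d)$ at the same time. We expect (\ref{asym}) to hold there as well, but have not proved it. We also do not treat the finer counts of \cite{Z}, in which the orders of all poles are prescribed.
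\end{rem}

\end{document}
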